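\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
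\newcommand{\cU}{\mathcal{U}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Typical Lyapunov exponents over irrational rotations]{Typical Lyapunov exponents of semisimple cocycles over irrational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any irrational rotation of the circle. We prove that almost every analytic $\SL(d,\R)$-cocycle over it, $d\ge 3$, has only nonzero Lyapunov exponents, and we describe their multiplicities. More generally, the top exponent is almost surely positive for every simply connected semisimple group without a compact Cartan subgroup. For every noncompact simply connected semisimple group it is positive on a dense set of smooth or analytic cocycles.
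\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an ergodic transformation of a probability space, and let $A$ be a bounded measurable map from that space to a noncompact semisimple group of matrices $G$. The products
$$
A^{(n)}(x)=A(f^{n-1}(x))\cdots A(f(x))A(x)
$$
grow at an almost surely constant exponential rate
$$
\lambda_1(A)=\lim_{n\to\infty}\frac1n\log\|A^{(n)}(x)\|\ge 0,
$$
the \emph{top Lyapunov exponent} of the cocycle. With $f$ fixed and $A$ varying in a space of smooth maps, there are two basic questions. Is the exponent positive on a \emph{dense} set? Is it positive for \emph{almost every} $A$?

For $G=\SL(2,\R)$, density was proved by Knill \cite{Knill} in $L^\infty$, and by Avila \cite{Avila} in all the usual regularity classes, over any non-periodic base. Xu \cite{Xu} extended this to the symplectic and pseudo-unitary groups. The proofs of Avila and Xu use the invariant complex structure of the symmetric space of $G$. There is no such structure for $\SL(d,\R)$ with $d\ge3$, and that case is recorded as unsolved by Bessa, Bochi, Cambrainha, Matheus, Varandas and Xu \cite{BBCMVX}.

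Affirmative answers to the second question have come from randomness in the base. After Furstenberg's theorem on independent products \cite{Furstenberg}, Viana \cite{Viana} showed that almost all $\SL(d,\R)$- and $\SL(d,\C)$-cocycles over a hyperbolic measure with product structure have a positive exponent. In \cite{BBCMVX} this was carried over to semisimple groups. Under a bunching condition the typical spectrum is simple \cite{BoV}.

An irrational rotation of the circle has no randomness at all, and for $\SL(2,\R)$ the second question then has a negative answer: by KAM theory, zero exponents occur with positive probability \cite{DS,AFK}. For larger groups, positivity is known at large coupling, by methods that go back to Herman \cite{Herman,DK}. Avila, Jitomirskaya and Sadel \cite{AJS} developed the theory of complex analytic cocycles of any dimension, and Wang, Xu and Zhou \cite{WXZ} studied simplicity in the symplectic case.

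In this paper we show that the failure for $\SL(2,\R)$ depends on the group. \emph{If $G$ is simply connected and has no compact Cartan subgroup, then over every irrational rotation almost all analytic cocycles have a positive exponent.} This covers $\SL(d,\R)$ for all $d\ge3$. For these groups we also show that typically no exponent vanishes, and we describe the typical multiplicities. Finally, we answer the density question over irrational rotations for all noncompact simply connected groups. There is no arithmetic assumption on the rotation and no smallness assumption on the cocycle.

Following Avila's global theory \cite{Global}, we divide the cocycles with zero exponent into critical and subcritical ones. The critical ones lie in countably many analytic hypersurfaces. The proof starts from the reflection argument of \cite{Global} and adds a second order obstruction. Near a subcritical cocycle we show that the zero set is too thin, along a sequence of scales, to have a density point. This step needs a quantitative form of almost reducibility. For $\SL(2,\R)$, almost reducibility of subcritical cocycles is Avila's theorem \cite{ARC}, and the higher dimensional problem is the subject of the recent preprint \cite{IM}. We claim no priority for the qualitative statement, and we include a short proof of the form that we use.

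Our methods are tied to one frequency. They say nothing about other bases, nor about almost every cocycle in a class of finite smoothness.

\section{Precise setting}\label{s.statements}

We fix an irrational number $\alpha$. The base dynamics is always $x\mapsto x+\alpha$ on $\T=\R/\Z$. We write $S_h=\{z\in\C/\Z:|\im z|\le h\}$ and $e_k(z)=e^{2\pi ikz}$. A function is called holomorphic on $S_h$ if it is continuous there and holomorphic in the interior.

\subsection{Lyapunov exponents and accelerations}\label{ss.lyapunov}

Let $A\colon S_h\to\GL(d,\C)$ be holomorphic. Denote by $\lambda_1(A,y)\ge\dots\ge\lambda_d(A,y)$ the Lyapunov exponents of $x\mapsto A(x+iy)$, the cocycle \emph{at height $y$}, and put $\lambda_i(A)=\lambda_i(A,0)$. We use the following results of \cite{AJS} (see Theorems 1.2--1.5 there).
\begin{itemize}
\item The exponents depend continuously on $A$.
\item Each sum $\lambda_1+\dots+\lambda_k$ is a convex, piecewise affine function of $y\in(-h,h)$, with slopes in $2\pi\mathbb Q$.
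\item If this sum is affine near $y$ and $\lambda_k(A,y)>\lambda_{k+1}(A,y)$, then the cocycle at height $y$ has a dominated splitting of index $k$. Such a splitting persists, and depends holomorphically on $z$ and on $A$.
\end{itemize}
So there are $y_0(A)>0$ and rational numbers $\omega_i(A)$, the \emph{accelerations}, such that
$$
\lambda_i(A,y)=\lambda_i(A)+2\pi\omega_i(A)\,y\qquad\text{for } 0\le y< y_0(A).
$$
For $0<y<y_0(A)$ the Oseledets splitting at height $y$ is dominated. We call its bundles the \emph{blocks} of $A$. They correspond to the distinct pairs $(\lambda_i(A),\omega_i(A))$.

\subsection{Space of cocycles}

Let $\bG\subset\SL(d,\C)$ be an algebraic group defined over $\R$, let $G=\bG\cap\SL(d,\R)$, and let $\fg\subset\fg_\C$ be their Lie algebras. We assume throughout that:
\begin{enumerate}
\item $\bG$ is connected and semisimple;
\item\label{i.sc} $\bG$ is simply connected;
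\item $G$ is noncompact.
\end{enumerate}
Condition \eqref{i.sc} concerns the complex group. Examples are $\SL(d,\R)$, $\SL(n,\mathbb H)$, $\mathrm{Sp}(2n,\R)$, $\mathrm{Sp}(p,q)$, $\mathrm{SU}(p,q)$, $\mathrm{Spin}(p,q)$, and the simply connected complex semisimple groups regarded as real groups.

Let $C^\omega_h(\T,G)$ be the set of holomorphic maps $S_h\to\bG$ that are real on $\T$, with the uniform topology. It is a separable Banach manifold modelled on $C^\omega_h(\T,\fg)$. The union $C^\omega(\T,G)$ of these spaces carries the inductive limit topology.

Let $u_1,u_2,\dots$ list the nonzero functions $X\cos2\pi kz$ and $X\sin 2\pi kz$, for $X$ in a basis of $\fg$, in order of increasing $k\ge0$. Normalize them so that $\sup_{S_h}\|u_j\|=1$ in the operator norm. Consider the random element
\begin{equation}\label{e.xi}
\xi=\sum_{j\ge1}2^{-j}s_ju_j,\qquad s_j\text{ independent and uniform in }[-1,1].
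\end{equation}

\begin{definition}
A set $\sZ\subset C^\omega_h(\T,G)$ is \emph{null} if, for every $A_0\in C^\omega_h(\T,G)$, the probability that $A_0e^{\xi}\in\sZ$ is zero. A property holds for \emph{almost every} cocycle if it holds outside a null set.
\end{definition}

This is prevalence in the sense of \cite{HSY}, with an explicit transverse measure. Null sets have empty interior.

\subsection{Statement of the results}

The group $G$ has no compact Cartan subgroup exactly when its maximal compact subgroup has smaller rank than $\bG$. This is the case for $\SL(d,\R)$ with $d\ge3$, for $\SL(n,\mathbb H)$ with $n\ge2$, for $\mathrm{Spin}(p,q)$ with $p$ and $q$ odd, and for all complex groups.

\begin{maintheorem}\label{t.ae}
Suppose that $G$ has no compact Cartan subgroup. For every irrational $\alpha$ and every $h>0$, almost every $A\in C^\omega_h(\T,G)$ satisfies $\lambda_1(A)>0$. In particular, these cocycles form an open and dense subset of $C^\omega_h(\T,G)$.
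\end{maintheorem}

\begin{maintheorem}\label{t.spectrum}
Let $d\ge3$, let $\alpha$ be irrational and let $h>0$. For almost every $A\in C^\omega_h(\T,\SL(d,\R))$:
\begin{enumerate}
\item[(a)] no Lyapunov exponent is zero;
\item[(b)] equal exponents have equal accelerations;
\item[(c)] the multiplicity of each exponent is the denominator of its acceleration, except that an exponent with acceleration zero may have multiplicity two.
\end{enumerate}
\end{maintheorem}

The exception in (c) is the one exhibited by a constant matrix with a pair of complex conjugate eigenvalues.

\begin{maintheorem}\label{t.dense}
Let $G$ be any group satisfying the three standing hypotheses, and let $\alpha$ be irrational. The cocycles with $\lambda_1(A)>0$ are dense in $C^r(\T,G)$ for $r=0,1,\dots,\infty$, and they are open and dense in $C^\omega(\T,G)$.
\end{maintheorem}

\begin{remark}
If $\bG$ is not simply connected, Theorems \ref{t.ae} and \ref{t.dense} hold for the cocycles homotopic to the identity, since these lift to the simply connected cover. The analytic statements can fail in other homotopy classes. Take $G=\mathrm{PGL}(2,\C)$, and let $A$ be close on $S_h$ to $\left(\begin{smallmatrix}0&e_1\\1&0\end{smallmatrix}\right)$, whose two exponents agree at every height. The gap $\lambda_1(A,y)-\lambda_2(A,y)$ is convex and uniformly small on $[-h,h]$. If it were positive at $0$, the two blocks would be line bundles, so the accelerations would be integers with sum $-1$. The gap would then have slope at least $2\pi$ in absolute value, which is impossible. So the projective class of every such $A$ has zero exponent.
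\end{remark}

\section{Proofs}\label{s.proofs}

A cocycle $A\in C^\omega_h(\T,G)$ with $\lambda_1(A)=0$ is \emph{critical} if $\omega_1(A)>0$, and \emph{subcritical} otherwise. Since $A$ is real, in the second case all its exponents vanish at all small heights of either sign.

Critical cocycles are treated in Subsection~\ref{ss.critical}. Subsections \ref{ss.asymptotic}--\ref{ss.groups} describe a single subcritical cocycle, and Subsection~\ref{ss.perturb} its perturbations. The theorems are proved in the last three subsections.

We write $\tau X(z)=X(z-\alpha)$ and $X^*(z)=\overline{X(\bar z)}$, and we call $X$ \emph{real} if $X^*=X$. A cocycle $A$ acts on vector and matrix functions by
$$
Uv=\tau(Av),\qquad \cU X=\tau(AXA^{-1}).
$$
We say that $X$ is \emph{$A$-invariant} if $\cU X=X$. For matrix functions holomorphic near a circle $\im z=y$ we put
$$
\langle X,Y\rangle=\int_\T\tr(XY)(x+iy)\,dx .
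$$
This pairing is $\cU$-invariant, and does not change when the circle is moved within the domain of holomorphy.

\subsection{Critical cocycles}\label{ss.critical}

\begin{lemma}\label{l.level}
Let $\sZ\subset C^\omega_h(\T,G)$. Suppose that near each $A\in\sZ$ there is a real-analytic function which is constant on $\sZ$ but is not constant near $A$. Then $\sZ$ is null.
\end{lemma}

\begin{proof}
The map $\xi\mapsto A_0e^\xi$ is a local analytic diffeomorphism on $\{\|\xi\|<\pi\}$. By separability it suffices to treat the zero set of a nonzero analytic function of $\xi$ on a ball. The $u_j$ span a dense subspace, so at each point some iterated partial derivative along them is nonzero. The zero set is therefore covered by countably many sets $\{g=0,\ \partial_{u_j}g\ne0\}$. Such a set meets each line of direction $u_j$ in a countable set, so it has probability zero by Fubini's theorem.
\end{proof}

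Let $E_A$ be a bundle of a dominated splitting at height $y$, and let $\pi_A$ be the projection onto it along the other bundles. Holomorphic bundles over an annulus are trivial, so we may fix a holomorphic frame of $E_A$. For $A'$ near $A$, the projection $\pi_A$ identifies $E_{A'}$ with $E_A$, and turns $A'|E_{A'}$ into a matrix cocycle $M_{A'}$ that depends analytically on $A'$. Since $\pi_A$ is $A$-invariant,
\begin{equation}\label{e.block}
M_A^{-1}\,\frac{d}{dt}\Big|_{t=0}M_{Ae^{t\eta}}=\pi_A\,\eta\,|E_A .
\end{equation}
Hence the sum $\Phi(A')=\int\log|\det M_{A'}(x+iy)|\,dx$ of the exponents on $E_{A'}$ is real-analytic, and
\begin{equation}\label{e.derivative}
\frac{d}{dt}\Big|_{t=0}\Phi(A'e^{t\eta})=\re\langle\pi_{A'},\eta\rangle .
\end{equation}

The first part of the next lemma is the reflection argument of \cite{Global}.

\begin{lemma}\label{l.reflection}
Let $0<y<h$, and let $\eta$ range over $C^\omega_h(\T,\fg)$.
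\begin{enumerate}
\item[(i)] If a $\fg_\C$-valued function $H$, holomorphic near $\im z=y$, satisfies $\re\langle H,\eta\rangle=0$ for all $\eta$, then $H$ extends holomorphically to $S_y$ and $H^*=-H$.
\item[(ii)] For $A'$ near $A\in C^\omega_h(\T,G)$, let $H_{A'}$ be an $A'$-invariant $\fg_\C$-valued function, holomorphic near $\im z=y$ and analytic in $A'$. Suppose that $\ad H_A(z)$ is diagonalizable with constant real eigenvalues, and that for some eigenvalue $\chi\ne0$ the eigenbundle $\fg_\chi$ is uniformly expanded by $\Ad A$ at height $y$. Then $\re\langle H_{A'},\eta\rangle$ does not vanish identically in $(A',\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The hypothesis says that the Laurent coefficients of $H=\sum c_ke_k$ satisfy $c_{-k}=-\overline{c_k}$. So the series converges near both circles $\im z=\pm y$, and hence between them.

(ii) Suppose that it vanishes identically. Fix $\eta$, and let $\dot H$ be the derivative of $H_{Ae^{t\eta}}$ at $t=0$. By (i), both $H=H_A$ and $\dot H$ extend to $S_y$. The projection $P$ onto $\fg_\chi$ is a fixed polynomial in $\ad H$, so it extends too, and it commutes with $\cU$. The bundle $\fg_{-\chi}$ is dual to $\fg_\chi$, so it is uniformly contracted at height $y$. From $H^*=-H$ we get $\fg_\chi(\bar z)=\overline{\fg_{-\chi}(z)}$. Therefore $\fg_\chi$ is uniformly \emph{contracted} at height $-y$.

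It follows that, for any holomorphic section $v$ of $\fg_\chi$ on $S_y$ and any trigonometric polynomial $\psi$, the numbers $\langle\cU^nv,\psi\rangle$ decay exponentially as $|n|\to\infty$. Indeed, we may integrate at height $-y$ for $n>0$, and at height $y$ for $n<0$.

Differentiating the invariance of $H_{A'}$ gives $\dot H=\cU(\dot H+[\eta,H])$. So $v=P\dot H$ satisfies $v-\cU^{-1}v=\chi P\eta$ on $S_y$. Summing a telescopic series, we obtain
$$
\sum_{n\in\Z}\langle\cU^nP\eta,\psi\rangle=0 .
$$
By linearity this holds for complex $\eta$ as well. Replacing $(\eta,\psi)$ by $(e_k\eta,e_{-k}\psi)$ multiplies the $n$-th term by $e^{-2\pi ikn\alpha}$. Thus the continuous function $\theta\mapsto\sum_n\langle\cU^nP\eta,\psi\rangle e^{2\pi in\theta}$ vanishes on a dense set. Its mean $\langle P\eta,\psi\rangle$ is then zero for all $\eta$ and $\psi$. So $P=0$, a contradiction.
\end{proof}

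\begin{proposition}\label{p.critical}
The critical cocycles form a null subset of $C^\omega_h(\T,G)$.
\end{proposition}

\begin{proof}
Fix a rational $y>0$ and a rational vector $\omega$. It suffices to treat the set $\sZ$ of critical $A$ such that $y<y_0(\Ad A)$ and the accelerations of $\Ad A$ are given by $\omega$. For $A\in\sZ$, the exponents of $\Ad A$ at height $y$ are the entries of $2\pi y\omega$. They are not all zero, because $\Ad$ has finite kernel.

Fix $A\in\sZ$, and call the distinct exponents $\chi_j$. For $A'$ near $A$, let $\pi_{j,A'}$ be the projections onto the continuations of the blocks of $\Ad A$, and let $\Phi_j(A')$ be the sums of the exponents on them. Then $\Phi=\sum\chi_j\Phi_j$ is constant on $\sZ$ near $A$. By \eqref{e.derivative} its derivative is $\re\langle H_{A'},\eta\rangle$, where the $A'$-invariant $\fg_\C$-valued function $H_{A'}$ is defined by
$$
\tr(H_{A'}X)=\sum_j\chi_j\tr(\pi_{j,A'}\ad X)\qquad\text{for } X\in\fg_\C .
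$$

Comparing growth rates in both time directions shows that exponents add under the bracket. So $\sum\chi_j\pi_{j,A}(z)$ is a derivation of $\fg_\C$, and equals $\ad D(z)$ for some $D(z)\in\fg_\C$. On each simple ideal of $\fg_\C$ the Killing form is a positive multiple of the trace form, and the component of $H_A$ is that same multiple of the component of $D$. Hence $\ad H_A$ is diagonalizable with constant real eigenvalues, not all zero, and its positive eigenbundles are uniformly expanded. By Lemma~\ref{l.reflection}(ii), $\Phi$ is not constant near $A$. Now apply Lemma~\ref{l.level}.
\end{proof}

\subsection{Asymptotic numbers}\label{ss.asymptotic}

We shall meet conjugacies of subexponential size with exponentially small errors. A variant of Robinson's asymptotic numbers \cite{LR} turns such statements into exact algebra.

Fix a sequence $q_n\to\infty$ of denominators of convergents of $\alpha$, and a free ultrafilter on the set of indices. From now on, limits in $n$ are taken along the ultrafilter, and ``for large $n$'' means for all $n$ in one of its members. We usually omit the index and write $q$ for $q_n$. Recall that
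\begin{equation}\label{e.separation}
|e^{2\pi ik\alpha}-1|>2/q\qquad\text{for } 0<|k|<q .
\end{equation}

A sequence is \emph{tame} if its size is at most $e^{o(q)}$. It is \emph{negligible} if, for some $c>0$, its size is at most $e^{-cq}$ for large $n$. Let $\F$ be the ring of tame sequences of complex numbers modulo negligible ones. A non-negligible sequence has a tame inverse, and a monic polynomial with tame coefficients has tame roots. So $\F$ is an algebraically closed field containing $\C$. The real sequences form an ordered subfield $\F_\R$.

Fix $\rho>0$. Let $\cR$ be the $\F$-algebra of sequences of holomorphic functions on $S_\rho$ with tame supremum on $S_\rho$, modulo those that are negligible on $\T$. By the three circles theorem, the latter are negligible on $S_{\rho/2}$. Let $\Gamma$ be the group of sequences of integers $k=o(q)$, two sequences being identified if they agree for large $n$. Each $k\in\Gamma$ defines a unit $e_k\in\cR$, and a Fourier coefficient $\hat\varphi(k)\in\F$ for each $\varphi\in\cR$. By \eqref{e.separation}, $k\mapsto e^{2\pi ik\alpha}$ is an isomorphism from $\Gamma$ onto a subgroup $\Lambda\subset\F^\times$.

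Representatives of $\varphi\in\cR$ satisfy $|\hat\varphi(j)|\le e^{o(q)-2\pi\rho|j|}$. So truncation to the frequencies $|j|\le\varepsilon q$ does not change $\varphi$, for any fixed $\varepsilon>0$. Looking at the largest coefficient, we also see that
\begin{equation}\label{e.fourier}
\hat\varphi(k)=0\ \text{ for all }k\in\Gamma\quad\Longrightarrow\quad\varphi=0 .
\end{equation}

\begin{lemma}\label{l.shift}
If $\mu\in\F\setminus\Lambda$, then $\tau-\mu$ is bijective on $\cR$. If $\mu=e^{-2\pi ik\alpha}$ with $k\in\Gamma$, then it vanishes on $\F e_k$ and is bijective on $\{\varphi:\hat\varphi(k)=0\}$.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{e.fourier}. By \eqref{e.separation}, the divisors $e^{-2\pi ij\alpha}-\mu$ with $|j|<q/2$ have modulus at least $1/q$, with at most one exception $j=j_n$. If $(j_n)\notin\Gamma$, a truncation removes this frequency. If $(j_n)\in\Gamma$, then either its divisor has a tame inverse or $(j_n)=k$. In all cases we get surjectivity by truncating and dividing the Fourier coefficients.
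\end{proof}

\subsection{Subcritical cocycles}\label{ss.subcritical}

\begin{proposition}\label{p.reduce}
Let $M\colon S_\rho\to\SL(d,\C)$ be holomorphic, with $\lambda_1(M,y)=0$ for $|y|\le\rho$. There are $B\in\GL(d,\cR)$ and $C\in\GL(d,\F)$ such that
$$
M(z)B(z)=B(z+\alpha)\,C,\qquad B(0)=I,
$$
and no quotient of two distinct eigenvalues of $C$ belongs to $\Lambda$.
\end{proposition}

\begin{proof}
Let $U$ be the operator associated to $M$. By unique ergodicity \cite{Furman} and the maximum principle, $\sup_{S_\rho}\|(M^{(j)})^{\pm1}\|$ grows subexponentially in $j$. All the estimates below are uniform in the auxiliary indices.

\emph{Step 1: a polynomial that almost annihilates the constants.}
Let $E$ be the space of $\C^d$-valued trigonometric polynomials with frequencies in $(-2q,2q]$, with the $L^2$ norm. It has dimension $m=4dq$, and is isometric to the space of functions on the grid $\frac1{4q}\Z/\Z$. Let $\Pi$ be the projection onto $E$ given by interpolation on this grid, and define $V\colon E\to E$ by $Vv=\tau\Pi(Mv)$.

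If $\alpha$ is replaced by its convergent $p/q$, then $V$ changes by $O(1/q)$ and becomes a weighted shift on the grid. For fixed $j\ne0$ and large $n$, the $j$-th power of this shift has trace zero and norm at most $\sup\|(M^{(|j|)})^{\pm1}\|+o(1)$. Consequently $\tr V^j=o(m)$ for each fixed $j\ne0$. Moreover, for each $\delta>0$ and large $n$, we have $\|V^j\|\le K_\delta e^{\delta|j|}$ for all $j\in\Z$.

So the roots $\mu$ of $D(\zeta)=\det(\zeta-V)$ approach the unit circle uniformly and become equidistributed on it. Hence
\begin{equation}\label{e.upper}
F(\zeta):=\frac1m\sum_\mu\log\max\Big(|\zeta-\mu|,\frac1{3q}\Big)\le\log^+|\zeta|+o(1)\qquad\text{for }|\zeta|\le3 .
\end{equation}
In particular the coefficients of $D$ are tame.

Fix a constant vector $v\in\C^d$, and let $0\le k<q$ and $0\le j\le m$. The functions $U^jv$ are tame on $S_\rho$, and $v_j:=U^j(e_kv)=e^{-2\pi ijk\alpha}e_kU^jv$. So the Fourier coefficients of $v_j$ and of $Mv_j$ outside $(-2q,2q]$ have negligible $\ell^1$ norm. Since $V\Pi v_j=\tau\Pi(Mv_j)$, the differences $\Pi v_j-v_j$ and $V\Pi v_j-\Pi v_{j+1}$ are negligible. By the bound on the powers of $V$, so is $v_j-V^jv_0$. The Cayley--Hamilton identity $D(V)=0$ now shows that
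\begin{equation}\label{e.annihilate}
D_k(U)v\ \text{ is negligible on }\T,\qquad\text{where } D_k(\zeta)=D(e^{-2\pi ik\alpha}\zeta).
\end{equation}

\emph{Step 2: choosing a good $k$ near each point.}
Tile the square $[-2,2]^2\subset\C$ by cells of side $q^{-2}$. The $D_k$ have $O(q^2)$ roots in all. So, after a translation smaller than a cell, all edges lie at distance at least $q^{-5}$ from all these roots. We claim that for each cell $c$ there is $k=k(c)$ such that $D_k$ has at most $8d$ roots in $c$, and
\begin{equation}\label{e.lower}
|D_k(\zeta)|\ge e^{-o(q)}\max(1,|\zeta|)^m\qquad\text{for }\zeta\in\partial c .
\end{equation}

Let $\zeta_0$ be the center of $c$, and put $\zeta_k=e^{-2\pi ik\alpha}\zeta_0$ for $0\le k<q$. Call a root \emph{near} $\zeta_k$ if it is within $1/(3q)$ of it. If $|\zeta_0|<1/2$ there are no near roots. Otherwise, by \eqref{e.separation}, each root is near at most one $\zeta_k$. So at least half of the $\zeta_k$ have at most $8d$ near roots.

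On the circle $|\zeta|=|\zeta_0|$, each term in the definition of $F$ has variation $O(\log q)$ and mean at least $\log^+|\zeta_0|-o(1)$. By the Denjoy--Koksma inequality, the average of the $F(\zeta_k)$ is at least $\log^+|\zeta_0|-o(1)$. In view of \eqref{e.upper}, $F(\zeta_k)\ge\log^+|\zeta_0|-o(1)$ for three quarters of the $k$.

Choose $k$ with both properties, and compare $|D_k(\zeta)|$ on $\partial c$ with $e^{mF(\zeta_k)}$. Each near root costs a factor of at worst $q^{-5}$, and each other root a factor of at worst $1-3/q$. This proves the claim. By equidistribution of the roots, \eqref{e.lower} also holds with $k=0$ on the outer boundary of the square.

\emph{Step 3: polynomials of bounded degree.}
Put
$$
Q_k(\zeta,U)=\frac{D_k(\zeta)-D_k(U)}{\zeta-U},\qquad
R_k(\zeta)=\frac{Q_k(\zeta,U)v}{D_k(\zeta)},\qquad
w_c=\frac1{2\pi i}\oint_{\partial c}R_{k(c)}(\zeta)\,d\zeta .
$$
Here $Q_k$ is a polynomial in two variables. By \eqref{e.lower}, $w_c$ is tame on $S_\rho$. We have
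$$
R_k(\zeta)-R_l(\zeta)=\frac{Q_k(\zeta,U)D_l(U)v-Q_l(\zeta,U)D_k(U)v}{D_k(\zeta)D_l(\zeta)} .
$$
By \eqref{e.annihilate}, this is negligible on $\T$ whenever both $k$ and $l$ satisfy \eqref{e.lower} at $\zeta$. So, up to a negligible error, the interior edges cancel in $\sum_cw_c$, and what remains is the integral of $R_0/2\pi i$ over the outer boundary. That integral equals $v$, because $R_0(\zeta)=v/\zeta+O(\zeta^{-2})$ at infinity. Thus $v-\sum_cw_c$ is negligible on $\T$.

Let $p_c$ be the monic polynomial whose roots are those of $D_{k(c)}$ in $c$. Its degree is at most $8d$. For $k=k(c)$ we have $(\zeta-U)R_k(\zeta)=v-D_k(U)v/D_k(\zeta)$. So on $\partial c$, up to a negligible error,
$$
p_c(U)R_k(\zeta)=p_c(\zeta)R_k(\zeta)-\frac{p_c(\zeta)-p_c(U)}{\zeta-U}\,v .
$$
The right side is holomorphic in $\zeta\in c$. Hence $p_c(U)w_c$ is negligible on $\T$.

\emph{Step 4: conclusion.}
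Decompose each vector of the standard basis in this way, and expand their determinant. There are polynomially many terms, so the largest one is not negligible. We obtain $w_1,\dots,w_d\in\cR^d$ with nonzero determinant, each annihilated by a nonzero polynomial in $U$ with coefficients in $\F$. Decomposing once more, we may assume that $w_j$ is a generalized eigenvector of $U$, with eigenvalue $\mu_j\in\F^\times$. Multiplying the $w_j$ by suitable $e_k$, we may also assume that $\mu_i/\mu_j\in\Lambda$ only when $\mu_i=\mu_j$.

Since $\det M=1$, the determinant of $d$ generalized eigenvectors of $U$ is a generalized eigenvector of $\tau$, for the product of the eigenvalues. By Lemma~\ref{l.shift}, $\det(w_1,\dots,w_d)$ is a nonzero multiple of some $e_k$. So $B=(w_1,\dots,w_d)$ is invertible over $\cR$.

Write $Uw_j=\sum_iC_{ij}w_i$. By Cramer's rule, $C_{ij}$ lies in the generalized eigenspace of $\tau$ for $\mu_j/\mu_i$. By Lemma~\ref{l.shift} it is constant if $\mu_i=\mu_j$, and zero otherwise. Thus $UB=BC$, where $C$ is constant and has eigenvalues $\mu_j$. Finally, replace $B$ by $BB(0)^{-1}$ and conjugate $C$ accordingly.
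\end{proof}

\subsection{The centralizer of a subcritical cocycle}\label{ss.groups}

Keep the notation of Proposition~\ref{p.reduce}, and let $C=C_se^N$ be the Jordan decomposition. The substitution $X=BYB^{-1}$ turns $\cU$ into $\Ad(C)\tau$. By Lemma~\ref{l.shift},
$$
\Mat_d(\cR)=\fa\oplus\fa',\qquad \fa=\{BYB^{-1}:Y\in\Mat_d(\F),\ YC_s=C_sY\},
$$
where $\cU-1$ is nilpotent on $\fa$ and bijective on $\fa'$. The two summands are orthogonal for the $\F$-valued pairing $\langle\cdot,\cdot\rangle$, which is nondegenerate on $\fa$. Let $p$ be the projection onto $\fa$.

We identify $\fa$ with the centralizer of $C_s$ by evaluating at $0$. It is a product of matrix algebras, and $N$ is its only nilpotent element such that $\cU|\fa=e^{\ad N}$. So the splitting and $N$ are determined by $\cU$. They are preserved by every linear or conjugate-linear algebra automorphism that commutes with $\cU$.

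Suppose now that $M\in C^\omega_\rho(\T,G)$, and put $\fz=\fa\cap(\fg_\C\otimes\cR)$. The operator $\cU$ commutes with $*$, and with the projection onto $\fg_\C$ that is orthogonal for the trace form. Hence $p$ maps $\fg_\C\otimes\cR$ onto $\fz$, the pairing is nondegenerate on $\fz$, and $N$ is real. Moreover $\fz=\fz_\R\oplus i\fz_\R$, where $\fz_\R$ is the set of real elements.

The next lemma is the only place where hypothesis \eqref{i.sc} is used. Its proof follows a pattern familiar from the Galois theory of difference equations; compare \cite{BG}.

\begin{lemma}\label{l.cartan}
The algebra $\fz$ contains $N$ and a Cartan subalgebra of $\fg\otimes\F$.
\end{lemma}

\begin{proof}
Being reductive, $\bG$ is the stabilizer of a vector $v$ in a rational representation of $\GL(d)$. The function $s=B^{-1}v$ satisfies $C\tau s=s$. By Lemma~\ref{l.shift} it is a finite sum $\sum e_kv_k$, with $k\in\Gamma$ and $Cv_k=e^{2\pi ik\alpha}v_k$. Evaluating at $0$ gives $v=\sum v_k$.

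If $Y\in\Mat_d(\F)$ commutes with $C_s$ and annihilates $v$, then it annihilates each $v_k$, so $BYB^{-1}$ annihilates $v$. Therefore $\fz$ is the whole centralizer of $C_s$ in $\fg\otimes\F$. Also $N\in\fz$, because $N$ annihilates the eigenvectors $v_k$.

Let $\Lambda_0\subset\F^\times/\Lambda$ be the subgroup generated by the eigenvalues of $C$. Let a character $\chi\in\mathbf D=\mathrm{Hom}(\Lambda_0,\F^\times)$ act by $\chi(\mu)$ on the $\mu$-eigenspace of $C_s$. It then acts by the same rule in every rational representation, so it fixes $v$. Thus $\mathbf D\subset\bG(\F)$. Distinct eigenvalues of $C$ are distinct modulo $\Lambda$, so $\mathbf D$ and $C_s$ have the same centralizer. It remains to put $\mathbf D$ inside a maximal torus of $\bG$.

For each prime $l$ the group $\Gamma/l\Gamma$ has $l$ elements, so the $l$-torsion of $\F^\times/\Lambda$ has at most $l^2$ elements. Hence $\mathbf D$ is generated by a torus $\mathbf D^0$ and two elements $a$, $b$ of finite order. The centralizer $\mathbf L$ of $\mathbf D^0$ in $\bG$ is connected and reductive, and its derived group is simply connected. By Steinberg's connectedness theorem \cite{Steinberg}, the centralizer of $a$ in $\mathbf L$ is connected. It is reductive of full rank, and a maximal torus of it containing $b$ contains all of $\mathbf D$.
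\end{proof}

\subsection{Perturbations with zero exponent}\label{ss.perturb}

\begin{lemma}\label{l.cone}
Let $C'$ be a complex matrix with $\|C'\|\le K$, where $K\ge1$. Let $M'$ be a continuous cocycle with $\lambda_1(M')=0$ and $\sup\|M'-C'\|\le\varepsilon\le1$. Then the spectral radius of $C'$ is at most $1+O(K\varepsilon^{1/d})$.
\end{lemma}

\begin{proof}
Triangularize $C'$ unitarily, and rescale the coordinates by successive powers of $\varepsilon^{1/d}$. Then $M'$ differs from the diagonal matrix of eigenvalues by at most $\theta=O(K\varepsilon^{1/d})$, in the operator norm of $\ell^\infty$. Suppose that the spectral radius exceeds $1+(2d+1)\theta$. Then some eigenvalue has a modulus $a>1+\theta$ such that no modulus lies in $(a-2\theta,a)$. Write $v=v_++v_-$, according to whether the modulus is at least $a$ or not. The cone $\|v_-\|\le\|v_+\|$ is invariant, and in it $\|v_+\|$ grows by a factor of at least $a-\theta>1$ at each step. This contradicts $\lambda_1(M')=0$.
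\end{proof}

Let $M$ be as in Proposition~\ref{p.reduce}. A \emph{curve through $M$} is a sequence of families $Me^{\gamma_n(t)}$, where $\gamma_n(0)=0$ and $\gamma_n(t)(z)$ is traceless, holomorphic and bounded by $1$ for $z\in S_\rho$ and $|t|\le r_n$, with $1/r_n$ tame. Its Taylor coefficients define a series $\gamma(t)\in\Mat_d(\cR)[[t]]$, and its \emph{velocity} is $\gamma'(0)$. The curve is \emph{neutral} if, for each integer $j\ge1$,
$$
\lambda_1\big(Me^{\gamma_n(t)}\big)=0\quad\text{at } t=e^{-q/j},\text{ for large }n.
$$
An element of $\fg$ is \emph{elliptic} if it is diagonalizable over $\C$ with imaginary eigenvalues.

\begin{proposition}\label{p.neutral}
Given a neutral curve, let $Z=p(\gamma'(0))$. There is a series
$$
X(t)=N+t\,\psi(\ad N)Z+O(t^2)\in\fa[[t]],\qquad\psi(u)=\frac u{1-e^{-u}},
$$
with the following properties.
\begin{enumerate}
\item[(i)] The coefficients of $\tr X(t)^2$ are real, and the first nonzero one, if any, is negative. The coefficients of $\tr X(t)^3$ are imaginary.
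\item[(ii)] Suppose that $M\in C^\omega_\rho(\T,G)$ and that $\gamma_n(t)\in C^\omega_\rho(\T,\fg)$ for real $t$. Then $X(t)\in\fz_\R[[t]]$, and $f(X(t))=0$ for every $\bG$-invariant polynomial $f$ on $\fg_\C$ that vanishes on the elliptic elements of $\fg$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first find $Y(t)\in t\fa'[[t]]$ and $Z(t)\in t\fa[[t]]$ such that
$$
e^{-\cU^{-1}Y(t)}\,e^{\gamma(t)}\,e^{Y(t)}=e^{Z(t)} .
$$
By the Campbell--Hausdorff formula, the equation at order $l$ says that $Z_l-(1-\cU^{-1})Y_l$ is the $l$-th coefficient of $\gamma$ plus a Lie polynomial in terms of lower order. It has a unique solution, and $Z_1=Z$. Thus $Be^{Y(t)}$ formally conjugates the curve to the constant $Ce^{Z(t)}$.

This constant equals $C_se^{X(t)}$, where $X(t)$ is the formal solution of
$$
X'=\psi(\ad X)\big(e^{-Z(t)}(e^{Z(t)})'\big),\qquad X(0)=N .
$$
The equation makes sense because $N$ is nilpotent. In case (ii), all these series are real and $\fg_\C$-valued, by Lemma~\ref{l.cartan}.

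Fix $L\ge3$, truncate the series after order $L$, and choose representatives of the coefficients. Working in a Jordan basis of $C$, we can take $C_s$ exactly diagonal, $N$ exactly nilpotent, and $X(t)$ commuting exactly with $C_s$. The finitely many identities between the coefficients hold on $\T$ up to an error $e^{-cq}$. Let $t=e^{-q/j}$, with $j$ so large that $e^{-cq}\le t^L$. Any tame factor is $t^{-o(1)}$. So $Me^{\gamma_n(t)}$ is conjugate to $C_se^{X(t)}+O(t^{L-1})$, and $M$ is conjugate to $C+O(t^{L-1})$.

Apply Lemma~\ref{l.cone} to these two cocycles and to their inverses. The eigenvalues of $C_se^{X(t)}$ and of $C_s$ have modulus $1+O(t^{L/2d})$. Hence the eigenvalues of $X(t)$ have real part $O(t^{L/2d})$. Up to errors $O(t^{L/3d})$, the number $\tr X(t)^2$ is therefore real and nonpositive, and $\tr X(t)^3$ is imaginary.

On the other hand, if the first nonzero coefficient of a series in $\F[[t]]$ has order $l$, then for large $j$ this term dominates the truncation, and it has size $t^{l+o(1)}$. Since $L$ is arbitrary, (i) follows.

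In case (ii), pass to a representative $X$ of the truncation that lies in $\fg$. This changes the eigenvalues negligibly. Let $X=X_e+X_h+X_n$ be its decomposition into commuting elliptic, hyperbolic and nilpotent elements of $\fg$. Then $f(X)=f(X_e+X_h)$ and $f(X_e)=0$. Conjugate $X_e$ and $X_h$ simultaneously into a fixed Cartan subalgebra of $\fg_\C$, on which the spectral radius is a norm. There $X_e$ is tame and $X_h=O(t^{L/2d})$. So $f(X)=O(t^{L/3d})$, and we conclude as before.
\end{proof}

Sets of positive probability contain many curves. Let $\cT$ be the $\F_\R$-vector space of tame sequences of real $\fg$-valued trigonometric polynomials of degree $o(q)$, modulo negligible ones. Its elements are tame on every strip.

\begin{lemma}\label{l.density}
Let $\sZ\subset C^\omega_h(\T,G)$ be a Borel set that is not null, and let $q_n\to\infty$. There are a subsequence of $(q_n)$, and a cocycle $A=A_0e^\xi\in\sZ$ with $\|\xi\|\le1$, such that the following holds for any free ultrafilter on the subsequence. Every element of $\cT$ can be multiplied by a nonzero scalar so that it has a bounded representative $(\eta_n)$ for which there is a bounded sequence $\xi'_n\in C^\omega_h(\T,\fg)$ with
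\begin{equation}\label{e.curves}
A_0\exp\big(\xi+t(\pm\xi'_n+l\eta_n)\big)\in\sZ\quad\text{at } t=e^{-q/j},\text{ for large }n,
\end{equation}
for each sign, each $l\in\Z$ and each $j\ge1$.
\end{lemma}

\begin{proof}
Choose $A_0$ such that $\sZ'=\{\xi:A_0e^\xi\in\sZ\}$ has positive probability. Let $\xi'=\sum4^{-j}s'_ju_j$, with a new independent family of uniform variables. The laws of $\xi$ and $\xi+t\xi'$ are within $O(t)$ in total variation. Approximating the indicator of $\sZ'$ in $L^1$ by bounded continuous functions, we get
$$
\mathbb P(\xi\in\sZ',\ \xi+t\xi'\notin\sZ')\to0\qquad\text{as } t\to0 .
$$
By a diagonal argument there is a subsequence along which, for almost every $\xi\in\sZ'$ and every $j$, the conditional probability that $\xi+e^{-q/j}\xi'\in\sZ'$ tends to $1$. Fix such a $\xi$.

An element of $\cT$ involves only the $u_j$ with $j=o(q)$. So after multiplication by a non-negligible scalar its coordinates $a_j$ satisfy $\sum4^j|a_j|\to0$. Then the law of $\pm\xi'+l\eta_n$ is within $o(1)$ of the law of $\xi'$ in total variation. Each of the countably many conditions \eqref{e.curves} therefore has probability tending to $1$. Enumerate them, and let $\xi'_n$ be a value of $\xi'$ that satisfies the longest possible initial segment of the first $n$.
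\end{proof}

The families \eqref{e.curves} are curves through $A$ with velocities $J(\pm\xi'+l\eta)$, where $J=\psi(\ad\xi)^{-1}$. The operator $J(z)$ on $\fg_\C$ is real, holomorphic and invertible on $S_h$. Let $J^{\mathsf T}$ be its transpose for the trace form. Applying \eqref{e.fourier} to $J^{\mathsf T}H$ gives, for $H\in\fg_\C\otimes\cR$,
\begin{equation}\label{e.span}
\langle H,J\eta\rangle=0\ \text{ for all }\eta\in\cT\quad\Longrightarrow\quad H=0 .
\end{equation}

\subsection{Proof of Theorem~\ref{t.ae}}

Every elliptic element of $\fg$ is conjugate into the Lie algebra $\mathfrak t$ of a maximal compact torus of $G$. By hypothesis $\dim\mathfrak t$ is smaller than the rank of $\bG$, which is the transcendence degree of the algebra of invariant polynomials. So some nonzero invariant polynomial $f$ vanishes on all elliptic elements. (For $\SL(d,\R)$ one can take $f(X)=\tr X^3$.)

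By Proposition~\ref{p.critical} it suffices to show that the set $\sZ$ of subcritical cocycles is null. It is a countable union of closed sets. Suppose it is not null. Let $A$ be given by Lemma~\ref{l.density}, applied to the denominators of $\alpha$, and apply Subsections \ref{ss.subcritical} and \ref{ss.groups} to $M=A$ with a small $\rho$.

By Lemma~\ref{l.cartan}, $f$ does not vanish identically on $\fz$. Since $N\in\fz$ and $\psi(\ad N)$ is invertible on $\fz$, the polynomial $W\mapsto f(N+\psi(\ad N)W)$ on $\fz$ is nonzero. Let $f_0$ be its nonzero homogeneous part of lowest degree $\nu$. For any neutral curve as in Proposition~\ref{p.neutral}(ii), the coefficient of $t^\nu$ in $f(X(t))$ is $f_0(Z)$. Hence $f_0(Z)=0$.

The curves \eqref{e.curves} are neutral. So
$$
f_0\big(p(J\xi')+l\,p(J\eta)\big)=0\qquad\text{for all } l\in\Z,
$$
and the coefficient of $l^\nu$ gives $f_0(p(J\eta))=0$. Thus $f_0$ vanishes on the $\F_\R$-subspace $p(J\cT)$. By \eqref{e.span}, no nonzero element of $\fz$ is orthogonal to this subspace, so it spans $\fz$ over $\F$. Therefore $f_0=0$, a contradiction.

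The last assertion of the theorem follows from the continuity of $\lambda_1$. \qed

\subsection{Proof of Theorem~\ref{t.spectrum}}

Fix a rational $y>0$ and a list of pairs $(r_j,\omega_j)$. Let $\sS$ be the Borel set of those $A$ for which $y<y_0(A)$ and the blocks $E_j$, in order, have dimensions $r_j$ and accelerations $\omega_j$. Countably many such sets cover the space, so we may work in one of them. Let $\pi_j$ be the projections, and let $\Phi_j$ be the sum of the exponents on $E_j$ at height $y$. For $A\in\sS$ the exponent at height $0$ corresponding to $E_j$ is
$$
\ell_j=\Phi_j/r_j-2\pi\omega_jy .
$$

\emph{Proof of (a).} By Lemma~\ref{l.level}, we need only consider those $A\in\sS$ with $\ell_j=0$ near which $\Phi_j$ is constant. We show that they have $\lambda_1(A)=0$, so that Theorem~\ref{t.ae} applies. This is clear if $r_j=d$. Otherwise, by \eqref{e.derivative} and Lemma~\ref{l.reflection}(i), the function $H=\pi_j-(r_j/d)I$ extends to $S_y$ with $H^*=-H$. Its two eigenvalues are then opposite, so $r_j=d/2$ and $\pi_j^*=I-\pi_j$. Over $\T$ we get an invariant splitting $\C^d=E_j\oplus\overline{E_j}$. By continuity in the height, all exponents on $E_j$ equal $\ell_j=0$, and the same holds on $\overline{E_j}$.

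\emph{Proof of (b).} Let $i<j$. The derivative of $\Phi_i/r_i-\Phi_j/r_j$ is $\re\langle H,\eta\rangle$, where $H=\pi_i/r_i-\pi_j/r_j$. The top eigenbundle of $\ad H$ is $\mathrm{Hom}(E_j,E_i)$, which is uniformly expanded at height $y$. By Lemmas \ref{l.reflection}(ii) and \ref{l.level}, the set $\{A\in\sS:\ell_i=\ell_j\}$ is null.

\emph{Proof of (c).} Fix a block $E$, with data $(r,\omega)$ and projection $\pi$, and let $b$ be the denominator of $\omega$. The determinant of the block cocycle $M_A$ has degree $-r\omega$, so $b$ divides $r$. Suppose that $r>b$ and that $\sS$ is not null. We must show that $(r,\omega)=(2,0)$. Let $A\in\sS$ be given by Lemma~\ref{l.density}, applied to the denominators of $\alpha/b$.

The cocycle $M=M_A/(\det M_A)^{1/r}$ takes values in $\SL(r,\C)$ and satisfies $M(z+1)=e^{2\pi i\omega}M(z)$. So it has period $b$, and its exponents vanish at all heights near $y$. After an affine change of variable, Propositions \ref{p.reduce} and \ref{p.neutral}(i) apply to it on a narrow strip around the circle $iy+\R/b\Z$. Pairings are now averages over that circle, and $\Lambda=\{e^{2\pi ik\alpha/b}:k\in\Gamma\}$.

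The translation $\sigma\colon z\mapsto z+1$ commutes with $\cU$, and it multiplies the eigenvalues of $U$ by $e^{-2\pi i\omega}$. This number has order exactly $b$ modulo $\Lambda$, since $\Lambda$ has no torsion. So $\sigma$ permutes the simple factors of $\fa$ in cycles of length $b$. Its fixed algebra is a product of matrix algebras whose sizes add up to $r/b\ge2$. Let $\fb$ be the traceless part of this fixed algebra. It contains $N$, and the pairing is nondegenerate on it. We regard its elements as $d\times d$ matrix functions of period $1$ that vanish on the other blocks.

Restricting \eqref{e.curves} to the block and normalizing the determinant gives curves through $M$. They are neutral, by the definition of $\sS$. For a velocity $\gamma'(0)$ of a curve through $A$, write $p_E(\gamma'(0))\in\fb$ for the projection of the velocity of the induced curve through $M$. By \eqref{e.block},
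$$
\langle H,p_E(J\eta)\rangle=\langle H,J\eta\rangle\qquad\text{for } H\in\fb .
$$
As in \eqref{e.span}, the $\F_\R$-subspace $\fs=p_E(J\cT)$ spans $\fb$ over $\F$.

Apply Proposition~\ref{p.neutral}(i) with $Z=p_E(J(\pm\xi'+l\eta))$. We have $\tr X(t)^2=2t\tr(NZ)+O(t^2)$. Since $Z$ can be replaced by $-Z$, it follows that $\tr(NZ)=0$. So $N$ is orthogonal to $\fs$, and $N=0$. Then $X(t)=tZ+O(t^2)$, so $\tr Z^2$ is real and $\tr Z^3$ is imaginary. Taking leading coefficients in $l$, and polarizing, we find
\begin{equation}\label{e.real}
\tr(HW)\in\F_\R\quad\text{and}\quad\tr H^3\in i\F_\R\qquad\text{for all } H,W\in\fs .
\end{equation}

We claim that each $H\in\fs$ has a real representative that is holomorphic and tame on a neighborhood of $S_y$. Let $c_k$ be the Laurent coefficients of a representative of $J^{\mathsf T}H$. By \eqref{e.real}, $\langle J^{\mathsf T}H,\eta\rangle$ is real for all $\eta\in\cT$. So $c_k-\overline{c_{-k}}$ is negligible for each $k\in\Gamma$. There is then $\varepsilon>0$ such that
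$$
|c_k-\overline{c_{-k}}|\le e^{-\varepsilon q}\qquad\text{for all }|k|\le\varepsilon q\text{ and large } n;
$$
otherwise a diagonal choice would produce a bad $k\in\Gamma$. The real trigonometric polynomial
$$
\re c_0+\sum_{0<k\le\varepsilon q}\big(c_{-k}e_{-k}+\overline{c_{-k}}\,e_k\big)
$$
is tame on a neighborhood of $S_y$, and it represents $J^{\mathsf T}H$. Applying $(J^{\mathsf T})^{-1}$ proves the claim.

The constant $\tr H^3$ can now be computed by averaging over $\T$, so it is real. By \eqref{e.real} it vanishes on $\fs$, and hence on $\fb$. If $r/b\ge3$, an element with eigenvalues $1,1,-2,0,\dots,0$ contradicts this. So $r/b=2$.

Choose $H\in\fs$ with $\tr H^2\ne0$. Then $H^2=\kappa\pi$, where $\kappa=\tr H^2/r$ is real and nonzero. By the claim, the Laurent coefficients of $\pi$ satisfy $\hat\pi(-k)=\overline{\hat\pi(k)}$ up to negligible errors. They do not depend on $n$, so they satisfy it exactly. Thus $\pi$ extends to a real invariant projection on $S_y$. The sum of the exponents on its image is an affine function of the height in $[-y,y]$, and it is even because $\pi$ and $A$ are real. Hence $\omega=0$, $b=1$ and $r=2$. \qed

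\subsection{Proof of Theorem~\ref{t.dense}}

Openness in $C^\omega(\T,G)$ follows from the continuity of $\lambda_1$. Suppose that $\lambda_1$ vanishes on a nonempty open subset $\sV$ of one of the spaces in the statement. Then $\sV$ meets each $C^\omega_h(\T,G)$ in an open set, which is nonempty for small $h$. By Proposition~\ref{p.critical}, $\sV$ contains a subcritical cocycle $A$.

It suffices to find an analytic $A'\in\sV$ and a real analytic $A'$-invariant function $X\colon\T\to\fg$ having an eigenvalue with nonzero real part. Indeed, in that case
$$
(A'e^{sX})^{(m)}(x)=A'^{(m)}(x)\,e^{msX(x)},
$$
so $\lambda_1(A'e^{sX})>0$ for all $s\ne0$, a contradiction.

\emph{Step 1: an invariant field of Cartan subalgebras.}
Apply Subsections \ref{ss.subcritical} and \ref{ss.groups} to $M=A$. For every $Z\in\fz_\R$, the curves $Ae^{\pm tZ}$ are neutral. Since $\tr X(t)^2=\pm2t\tr(NZ)+O(t^2)$, Proposition~\ref{p.neutral}(i) gives $\tr(NZ)=0$. So $N=0$, and $\cU$ is the identity on $\fz$.

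By Lemma~\ref{l.cartan}, some $Z\in\fz_\R$ is regular semisimple. Represent it by $Z_n\in C^\omega_\rho(\T,\fg)$. On $S_{\rho/2}$, the function $\cU^{-1}Z_n$ differs negligibly from $Z_n$. By Lemma~\ref{l.shift}, each invariant polynomial of $Z_n(z)$ differs negligibly from its value at $0$. In particular $Z_n(z)$ is regular semisimple, and the values of the roots on it have tame inverses. Let $\fh(z)$ be its centralizer in $\fg_\C$.

Consider the map $(Y,W)\mapsto\Ad(e^Y)(Z_n(z)+W)$, for $Y\in\fh(z)^\perp$ and $W\in\fh(z)$. Its derivative at the origin has a tame inverse, and its second derivative is tame. By the inverse function theorem, it takes the value $\cU^{-1}Z_n(z)$ at a unique negligible point $(Y(z),W(z))$, which is holomorphic in $z$ and real. So $A_n=Ae^Y$ tends to $A$ on $S_{\rho/2}$, and $\Ad A_n(z)$ maps $\fh(z)$ onto $\fh(z+\alpha)$.

The isomorphisms $\fh(0)\to\fh(z)$ induced by $\bG$ form one orbit of the Weyl group. Exactly one of them, $\iota_z$, sends $Z_n(0)$ to an element whose root values are negligibly close to those of $Z_n(z)$. By uniqueness, $\iota_z$ is holomorphic and real, and $\iota_{z+\alpha}=\Ad A_n(z)\,\iota_z$. So each $H\in\fh(0)\cap\fg$ extends to a real $A_n$-invariant function $\iota H$.

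Fix $n$ so large that $A_n\in\sV$, and that the exponents of $\Ad A_n$ at heights $\pm\rho/4$ are smaller than $\rho$ in absolute value. If some $H\in\fh(0)\cap\fg$ is not elliptic, take $A'=A_n$ and $X=\iota H$.

\emph{Step 2: creating a resonance.}
Otherwise every root $\beta$ is imaginary on $\fh(0)\cap\fg$, and $*$ exchanges the root bundles of $\beta$ and $-\beta$. Since $G$ is noncompact, the trace form is not negative definite on $\fg$. So there is a root $\beta$ whose root bundle has a nowhere zero holomorphic section $R$ with $\tr(RR^*)>0$ on $\T$. Normalize it so that $\tr(RR^*)=1$. Then
$$
\Ad A_n(z)\,R(z)=a(z)\,R(z+\alpha),\qquad |a|=1\text{ on }\T .
$$
The exponent on this line bundle at height $y$ is $-2\pi y\deg a$. By the choice of $n$ the degree is zero, so $a=e^{2\pi i\varphi}$ with $\varphi$ real analytic.

Choose integers $k$, $k'$ and a real trigonometric polynomial $g$ such that
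$$
\delta(z)=k\alpha+k'+g(z+\alpha)-g(z)-\varphi(z)
$$
is very small on $S_{\rho/4}$. Take $H\in\fh(0)\cap\fg$ with $\beta(H)=2\pi i$, and put $A'=A_n\exp(\delta\,\iota H)$. Then $A'\in\sV$, and $R'=e^{2\pi ig}e_kR$ is $A'$-invariant. The real invariant function $X=R'+R'^*$ satisfies $\tr X^2=2$, so it has an eigenvalue with nonzero real part. This completes the proof. \qed

\end{document}
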